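\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb,algorithmic,algorithm}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fin}{\mathrm{fill}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title{A Faster Algorithm for Proper Interval Completion and a Tight Lower Bound for Minimum Fill-in}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We consider two problems that ask whether $k$ new edges can put a graph into a given class. For proper interval completion we give a deterministic polynomial-space algorithm with runtime $O^*(2^{O(\sqrt{k}\log k)})$. This improves the $O^*(2^{O(k^{2/3}\log k)})$ runtime of Bliznets, Fomin, Pilipczuk and Pilipczuk and answers their question. For minimum fill-in we show that runtime $O^*(2^{o(\sqrt{k}\log k)})$ would refute the exponential time hypothesis. Hence the algorithm of Fomin and Villanger is optimal, logarithm included. Our algorithm starts from the way Karpinski and Schudy account for expensive vertices in tournament rankings.
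\end{abstract}

\section{Introduction}

Imagine that a laboratory has cloned equal-length fragments of a chromosome and tested every pair for overlap. Some true overlaps went undetected, so no arrangement of the fragments on a line explains the results. One would like the arrangement that assumes the fewest missed overlaps. The intersection graphs of equal-length intervals are the \emph{proper interval graphs}, and \emph{proper interval completion} (PIC) asks whether a given $n$-vertex graph can be made into one by adding at most $k$ edges. This problem is NP-hard \cite{GKS}.

Our concern is the dependence of the runtime on $k$, and we write $O^*(\cdot)$ to suppress factors polynomial in $n$. Kaplan, Shamir and Tarjan \cite{KST} solved PIC in time $O^*(2^{O(k)})$. Bliznets, Fomin, Pilipczuk and Pilipczuk \cite{BFPP} achieved $O^*(2^{O(k^{2/3}\log k)})$, which to our knowledge is still the best bound. Completion to chordal, interval, trivially perfect and threshold graphs takes time $O^*(2^{O(\sqrt{k}\log k)})$ \cite{FV,BFPP2,DFPV}, and it is asked in \cite{BFPP} whether the same holds for PIC. We show that it does.

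\begin{theorem}\label{thm:pic}
Proper interval completion has a deterministic algorithm with runtime $2^{O(\sqrt{k}\log k)}+n^{O(1)}$ and space $n^{O(1)}$.
\end{theorem}

A conjecture on approximating minimum bisection excludes runtime $O^*(2^{o(\sqrt k)})$ for PIC \cite{BCKMP}. We do not determine whether the logarithm in Theorem \ref{thm:pic} is needed.

Our starting point is the algorithm of Karpinski and Schudy \cite{KS} for feedback arc set in tournaments. They observe that a ranking of cost $k$ has only $O(\sqrt k)$ vertices of cost above $\sqrt k$, and that local optimality nearly determines where the other vertices belong. As a result only $O(\sqrt k)$ vertices are in doubt at any point of the ranking. We apply this reasoning to each stretch of a ranking separately, with the cost of the stretch in place of $k$.

\medskip

The best known completion problem comes from sparse Gaussian elimination. A graph is \emph{chordal} if it has no induced cycle of length four or more. \emph{Minimum fill-in} asks whether a graph can be made chordal by adding at most $k$ edges. It is NP-hard \cite{Yan}. Fomin and Villanger \cite{FV} solved it in time $O^*(2^{O(\sqrt k\log k)})$ and asked how tight this bound is.

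The \emph{exponential time hypothesis} (ETH) \cite{IPZ} states that 3-SAT on $N$ variables needs time $2^{\Omega(N)}$. Bliznets et al.\ \cite{BCKMP} proved that the exponent for minimum fill-in is at least $k^{1/4}/\log^{O(1)}k$ under the ETH, and of order at least $\sqrt k$ under the bisection conjecture. Cao and Sandeep \cite{CS} obtained $k^{1/2-\delta}$ under the ETH, for every $\delta>0$. For tournaments, the argument of \cite{KS} lowered an exponent of $\sqrt k\log k$ \cite{ALS} to $\sqrt k$, so one might expect the same here. We rule this out.

\begin{theorem}\label{thm:fill}
Unless the ETH fails, minimum fill-in has no algorithm with runtime $O^*(2^{o(\sqrt{k}\log k)})$.
\end{theorem}

The count in the proof resembles the accounting of \cite{KS}. A budget of $k$ pays for about $\sqrt k$ vertices of cost $\sqrt k$. In a tournament each vertex in doubt carries one bit. We build graphs in which each of these expensive vertices is chosen from $k^{\Omega(1)}$ candidates, and so carries $\Omega(\log k)$ bits.

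\medskip

Section \ref{sec:pic} treats PIC, with the algorithm in Section \ref{sec:alg} and its analysis in Section \ref{sec:ana}. Section \ref{sec:fill} treats minimum fill-in, with the reduction in Section \ref{sec:red} and its analysis in Section \ref{sec:ana2}. The two sections can be read independently.

\section{Proper interval completion}\label{sec:pic}

\subsection{Algorithm}\label{sec:alg}

The algorithm rests on three observations. First, an optimal ranking can be cut into cells so that a cell charged with $m$ new edges is determined by about $1+\sqrt m$ numbers (Lemma \ref{lem:cells}). Second, the cells interact along the edges of a planar graph (Lemma \ref{lem:planar}). Third, the squares of the description lengths sum to $O(k)$, so this planar graph has a balanced separator described by $O(\sqrt k)$ numbers. We guess the separator and recurse.

Describing a prefix of a canonical ranking by the neighborhoods of a few cheap vertices is an idea of \cite{BFPP}, where one global threshold defines cheapness. Guessing separators of a planar graph defined by the unknown solution is familiar from geometric problems, see e.g.\ \cite{MP}.

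Let $G=(V,E)$ be the input, with $V=\{1,\dots,n\}$. We write $N[A]$ for the closed neighborhood of $A$ in $G$, and $N_H[A]$ for that in a graph $H$. A \emph{ranking} is a linear order of $V$. It is an \emph{umbrella ranking} of $H$ if the ends of every edge of $H$, together with all vertices between them, form a clique. We use the following known results.
\begin{enumerate}
\item[(F1)] A graph is a proper interval graph if and only if it has an umbrella ranking \cite{LO}.
\item[(F2)] For every proper interval graph on $n$ vertices there are integers $U\le n$ and $x_v\ge0$ such that distinct $u,v$ are adjacent exactly when $|x_u-x_v|\le U$ \cite{CKNOS}.
\item[(F3)] A PIC instance reduces in polynomial time to an equivalent one with $k^{O(1)}$ vertices and parameter at most $k$ \cite{BP}.
\item[(F4)] There is a constant $\gamma$ with the following property \cite{Dji,ADGM}. If the vertices of a planar graph carry numbers $w_s\ge0$ with $\sum_s w_s^2\le\kappa$, then they can be partitioned into $X_0,X_1,X_2$ so that no edge joins $X_1$ to $X_2$, $\sum_{s\in X_0}w_s\le\gamma\sqrt\kappa$, and $\sum_{s\in X_i}w_s^2\le 2\kappa/3$ for $i=1,2$.
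\end{enumerate}
The last of these is the planar separator theorem with vertex costs $w_s$ and vertex weights $w_s^2$.

Given a ranking, let $A_i$ be its prefix of size $i$, and let $r(i)$ be the least $j$ with $N[A_i]\subseteq A_j$. The smallest supergraph of $G$ for which this is an umbrella ranking joins positions $i<j$ exactly when $j\le r(i)$. It has $\sum_i(r(i)-i)$ edges. For a chain $\cK$ of subsets of $V$ define
\[
c(\cK)=|\{(A,B)\in\cK\times\cK : N[A]\not\subseteq B\}|.
\]
The prefixes of a ranking form a maximal chain with $c=\sum_i r(i)$. By (F1), PIC therefore amounts to minimizing $c$ over maximal chains.

A \emph{gap} of a chain is a pair of consecutive members that differ in at least two vertices. A set \emph{lies in} the gap if it is strictly between these two members. A \emph{segment} is a chain without gaps. A \emph{word} is an integer between $0$ and $n^2$. The proofs of Lemmas \ref{lem:prefix}--\ref{lem:cells} define a polynomial-time \emph{decoder}, which reads $G$ and a string of words and either outputs a segment or rejects.

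Algorithm \ref{alg} receives a chain $\cK$, a set $\cG$ of its gaps, and a budget $\kappa$. Unless it fails, it returns $\cK$ with the gaps of $\cG$ completely filled and nothing else added.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\STATE If $\cG=\emptyset$, return $\cK$. Otherwise, if $\kappa<1$, fail.
\FOR{each list of nonempty strings with at most $\gamma\sqrt\kappa$ words in total}
\STATE Decode the strings and add the resulting sets to $\cK$, obtaining $\cK'$.
\IF{$\cK'$ is a chain whose new members all lie in gaps of $\cG$}
\FOR{each partition $\cG_1,\cG_2$ of those gaps of $\cK'$ that are within gaps of $\cG$}
\STATE Record $\textsc{Solve}(\cK',\cG_1,2\kappa/3)\cup\textsc{Solve}(\cK',\cG_2,2\kappa/3)$, unless a call fails.
\ENDFOR
\ENDIF
\ENDFOR
\STATE Return a recorded chain minimizing $c$, or fail if there is none.
\end{algorithmic}
\caption{$\textsc{Solve}(\cK,\cG,\kappa)$. The initial call has $\cK=\{\emptyset,V\}$, its single gap, and $\kappa=\alpha k$, where $\alpha$ is the constant of Lemma \ref{lem:cells}. The runtime is $n^{O(\sqrt k)}$.}
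\label{alg}
\end{algorithm}

\subsection{Analysis}\label{sec:ana}

Assume that $G$ is connected, $n\ge2$, $1\le k\le n^2$, and some completion adds at most $k$ edges. Apply (F2) to an optimal completion and fix the resulting $U$. Among all vectors $x$ of nonnegative integers that represent an optimal completion with this $U$, choose one minimizing $\sum_v x_v$. Let $H$ be the completion it represents. All coordinates are at most $n^2$, since $G$ is connected.

Let $\pi^*$ sort the vertices by $x_v$, breaking ties by index. It is an umbrella ranking of $H$, so its chain of prefixes minimizes $c$.

Every vertex $v$ gives three \emph{events}: a \emph{center} at $x_v$ and two \emph{borders} at $x_v\pm(U+\frac12)$. The \emph{price} of each is the number of edges of $E(H)\setminus E$ at $v$. The prices sum to at most $6k$. Sort the events by coordinate, breaking ties arbitrarily.

Scan the events from left to right and cut them into \emph{blocks}. Close the current block as soon as the following holds for both kinds of event, centers and borders: the block has an event of that kind whose price is at most the number of its events of that kind. Number the closed blocks $1,\dots,h$. Let block $h+1$ consist of the leftover events, if any, and let block $0$ be empty. Write $m_j$ for the total price of block $j$, and put $s_j=1+\sqrt{m_j}$.

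The next lemma is our local form of the count of expensive vertices in \cite{KS}.

\begin{lemma}\label{lem:block}
Every closed block $j$ contains a center and a border of price at most $s_j$. Every block $j$ has at most $s_j$ centers or at most $s_j$ borders.
\end{lemma}
\begin{proof}
Suppose a closed block has $a$ events of one kind, the cheapest of price $q$. Then $q\le a$, so $q^2\le aq\le m_j$.

For the second claim, remove the last event if the block is closed. The closing condition now fails for some kind. If $a$ events of that kind remain, each has price greater than $a$, so $a^2\le m_j$. \qed
\end{proof}

In each closed block $j$ fix a border of price at most $s_j$. Let $p_j$ be its coordinate and let $S_j=\{v:x_v<p_j\}$. Put $S_0=\emptyset$ and $S_{h+1}=V$. These sets are prefixes of $\pi^*$.

\begin{lemma}\label{lem:prefix}
The set $S_j$ can be computed in polynomial time from $G$ and $O(s_j)$ words.
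\end{lemma}
\begin{proof}
We may assume $1\le j\le h$. Let $y$ be the vertex of the fixed border, let $p=p_j$, and let $u$ be a vertex whose center is in the block and has price at most $s_j$. Listing $u$, $y$ and their new neighbors gives $N_H[u]$ and $N_H[y]$. We assume $p=x_y-U-\frac12$. In the other case the mirror image of the argument computes $V\setminus S_j$.

The vertices outside $N_H[y]$ are those of $S_j$ and those of $R=\{v:x_v>x_y+U\}$, and no edge joins these two sets. Let $D$ consist of the vertices of $S_j$ with a $G$-neighbor outside $S_j$. Since $G$ is connected, every component of $G[S_j]$ meets $D$. It is therefore enough to describe a set $T$ that contains $D$ and avoids $R$. Then $S_j$ is the union of the components of $G-N_H[y]$ that meet $T$.

Suppose the block has at most $s_j$ borders. Let $q$ be whichever of $p\pm\frac12$ is on the same side of $p$ as $x_u$, and let $T=\{v:|x_v-q|\le U\}$. The coordinates of $D$ lie in $[p+\frac12-U,\,p-\frac12]$, so $D\subseteq T$. Since $q+U\le x_y$, the set $T$ avoids $R$. It differs from $N_H[u]$ only in vertices with a border between $q$ and $x_u$. Such borders belong to the block, so we can list the difference.

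Otherwise the block has at most $s_j$ centers. If $x_u>x_y$, the center of $y$ is in the block and we replace $u$ by $y$. So assume $x_u\le x_y$. Let $Y$ be the set of vertices with coordinates strictly between $p$ and $x_u$. Their centers belong to the block, so we can list $Y$. Put $T=N_H[u]\cup N[Y]$. All coordinates in $Y\cup\{u\}$ are at most $x_y$, so $T$ avoids $R$. Each $a\in D$ has a $G$-neighbor $a'$ with $x_a<p<x_{a'}$. If $x_a\le x_u\le x_{a'}$ then $a\in N_H[u]$. If not, then $a$ or $a'$ is in $Y$. Hence $D\subseteq T$. \qed
\end{proof}

For $0\le j\le h$ let $B_j=S_{j+1}\setminus S_j$. This set may be large, but local optimality places almost all of it.

\begin{lemma}\label{lem:order}
The order of $B_j$ in $\pi^*$ can be computed in polynomial time from $G$, $B_j$ and $O(s_j+s_{j+1})$ words.
\end{lemma}
\begin{proof}
We compute $x_v$ for all $v\in B_j$. The centers of these vertices lie in blocks $j$ and $j+1$. For each $i\in\{j,j+1\}$ such that block $i$ has at most $s_i$ centers, list the vertices of those centers with their coordinates. Let $B'$ be the rest of $B_j$ and assume it is nonempty.

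Let $I$ be the smallest interval containing the coordinates of $B'$. Every event with a coordinate in the interior of $I$ belongs to a block containing a center of $B'$. By Lemma \ref{lem:block}, the set $Y$ of vertices with a border in $I$ thus has size at most $s_j+s_{j+1}$. List $U$, the ends of $I$, and $Y$ with its coordinates.

Let $v\in B'\setminus Y$. Moving $x_v$ to another integer $q\in I$ changes only adjacencies between $v$ and $Y$. The new graph contains $G$ exactly when $|q-x_y|\le U$ for all $y\in Y\cap N[v]$. Among these feasible $q$, the value $x_v$ minimizes $|\{y\in Y:|q-x_y|\le U\}|$, because $H$ is optimal. It is the smallest minimizer, because $\sum_v x_v$ is minimum. So $x_v$ can be found by trying every $q$. \qed
\end{proof}

From now on $A_i$ and $r(i)$ refer to $\pi^*$.

\begin{lemma}\label{lem:cells}
There are integers $0=a_0<a_1<\dots<a_\ell=n$ and $w_1,\dots,w_\ell\ge1$ such that each segment $\{A_i:a_{s-1}\le i\le a_s\}$ is decoded from a string of $w_s$ words, and $\sum_s w_s^2\le\alpha k$ for an absolute constant $\alpha$.
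\end{lemma}
\begin{proof}
Call $j\in\{0,\dots,h\}$ \emph{clean} if $m_j=m_{j+1}=0$. At most $12k$ indices are not clean. For each of them take the segment from $S_j$ to $S_{j+1}$. By Lemmas \ref{lem:prefix} and \ref{lem:order} its squared description length is $O(1+m_j+m_{j+1})$, and these bounds sum to $O(k)$.

For each of the at most $12k+1$ maximal runs $j,\dots,j'$ of clean indices, take the segment from $S_j$ to $S_{j'+1}$. We show that $O(1)$ words describe it. Lemma \ref{lem:prefix} gives its two ends, and hence $B=S_{j'+1}\setminus S_j$. Every $v\in B$ has $N[v]=N_H[v]$. List the first vertex of $B$. Given a nonempty prefix $A$ in the segment, we claim that the next vertex $v_0$ is the $v\in B\setminus A$ that maximizes $|N[v]\cap A|$, then minimizes $|N[v]|$, and then has the least index.

Indeed, the sets $N_H[v]$ are intervals of $\pi^*$, and both their ends are nondecreasing along $\pi^*$. So $v_0$ maximizes $|N[v]\cap A|$, and the maximum is positive since $H$ is connected. Any other maximizer $v$ has the same left end, so $N[v]\supseteq N[v_0]$. If equality holds then $x_v=x_{v_0}$, since otherwise we could lower $x_v$ to $x_{v_0}$ without changing $H$. In that case $v_0$ has the smaller index. This proves the claim.

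Finally, discard the segments that consist of a single set. \qed
\end{proof}

We call the positions $a_{s-1}+1,\dots,a_s$ \emph{cell} $s$. Let $\rho(s)$ be the cell containing position $r(a_s)$, and put $\rho(0)=1$. The function $\rho$ is nondecreasing. Define a graph $P$ on the cells by joining $s$ to $s+1$ and to every $s'\ne s$ with $\rho(s-1)\le s'\le\rho(s)$. The run of cells $s,\dots,t$ \emph{spans} the pair $(A_{a_{s-1}},A_{a_t})$.

\begin{lemma}\label{lem:planar}
The graph $P$ is planar. Suppose that gaps $g$ and $g'$ are spanned by disjoint runs of cells with no edge of $P$ between them. Then either $N[A]\subseteq B$ for all sets $A$ in $g$ and $B$ in $g'$, or this holds for no such $A$ and $B$.
\end{lemma}
\begin{proof}
We draw $P$ on the cylinder $\mathbb R\times(\mathbb R/\mathbb Z)$, as one does for graphs with a one-queue layout (cf.\ \cite{HR}). Put cell $s$ at $(s,0)$ and join consecutive cells along this line. Draw each remaining edge from $s$ to $s'$ as the curve $((1-z)s+zs',z)$, $0\le z\le1$. Any two such edges can be named $ss'$ and $tt'$ with $s\le t$ and $s'\le t'$, so their interiors are disjoint.

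Let $g$ be spanned by $s,\dots,t$ and $g'$ by $s',\dots,t'$. The second run avoids $[\rho(s-1),\rho(t)]$, so $s'>\rho(t)$ or $t'<\rho(s-1)$. In the first case $r(a_t)\le a_{s'-1}$, and
\[
N[A]\subseteq N[A_{a_t}]\subseteq A_{a_{s'-1}}\subseteq B.
\]
In the second case $r(a_{s-1})>a_{t'}$. Then $N[A_{a_{s-1}}]$, a subset of $N[A]$, is not contained in $A_{a_{t'}}$, a superset of $B$. \qed
\end{proof}

\begin{lemma}\label{lem:rec}
Suppose $\cK$ consists of prefixes of $\pi^*$, each gap of $\cG$ is spanned by a run of cells, and these cells have $\sum w_s^2\le\kappa$. Let $\cK^*$ be $\cK$ with the gaps of $\cG$ filled according to $\pi^*$. Then $\textsc{Solve}(\cK,\cG,\kappa)$ returns a chain of cost at most $c(\cK^*)$.
\end{lemma}
\begin{proof}
We use induction on the recursion. The case $\cG=\emptyset$ is trivial, and otherwise $\kappa\ge1$. Apply (F4) to the subgraph of $P$ induced by the cells of $\cG$. One of the lists tried describes exactly the cells of $X_0$. For that list, each remaining gap within $\cG$ is spanned by a run of cells outside $X_0$. A run is connected in $P$, so it lies in $X_1$ or in $X_2$. This defines a partition $\cG_1,\cG_2$ for which both recursive calls satisfy the hypothesis.

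Let $\cK_i$ be $\cK'$ with the gaps of $\cG_i$ filled in any way. Then
\[
c(\cK_1\cup\cK_2)=c(\cK_1)+c(\cK_2)-c(\cK')+\chi,
\]
where $\chi$ is the contribution of pairs with one new set from each $\cK_i$. By Lemma \ref{lem:planar}, $\chi$ does not depend on the fillings. By induction, each returned $\cK_i$ costs no more than the filling given by $\pi^*$. So the recorded union costs at most $c(\cK^*)$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{thm:pic}]
By (F3) we may assume $n=k^{O(1)}$. Proper interval graphs are closed under induced subgraphs and disjoint unions, so the optimum is the sum of the optima of the components. Run Algorithm \ref{alg} on each component with at least two vertices. Any chain it returns gives a completion. By Lemmas \ref{lem:cells} and \ref{lem:rec}, it returns an optimal one whenever the optimum is at most $k$.

The recursion has depth $O(\log k)$, and a call at depth $i$ tries $n^{O(\sqrt{(2/3)^i k})}$ lists. Each decoded segment raises the number of gaps by at most one. Every call therefore has $O(\sqrt k)$ gaps, and tries $2^{O(\sqrt k)}$ partitions per list. Multiplying over the levels gives runtime $n^{O(\sqrt k)}2^{O(\sqrt k\log k)}=2^{O(\sqrt k\log k)}$. A call needs to keep only its best chain so far, so the space is polynomial. \qed
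\end{proof}

\section{Minimum fill-in}\label{sec:fill}

\subsection{Reduction}\label{sec:red}

We encode a formula on $N$ variables by $t=O(N/\log N)$ long paths. An optimal elimination ordering leaves one vertex of each path, its \emph{token}, for the end. The tokens cost $O(t^2)$ edges, and this cost does not depend on which vertices are chosen. The remaining cost is $o(N^2/\log^2N)$, and it measures how many clauses the token positions satisfy. Packing variables into bundles of logarithmic size is standard in such lower bounds \cite{LMS}, and a related grouping of constraints appears in \cite{CFG}.

We write $\fin(G)$ for the least number of edges that make $G$ chordal, $N(A)$ for $N[A]\setminus A$, and $[\cdot]$ for the indicator of a condition. Given an ordering of the vertices of a graph, let $C_v$ be the component of $v$ in the subgraph induced by $v$ and its predecessors. Joining every $v$ to $N(C_v)$ gives a chordal supergraph with $\sum_v|N(C_v)|$ edges. It is contained in every chordal supergraph for which the ordering is a \emph{perfect elimination ordering}, meaning that the later neighbors of each vertex form a clique \cite{RTL}.

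\subsubsection*{The token problem.}
An instance consists of an integer $L\ge2$, a graph $R$ properly colored with $\{1,2,3\}$, and a multiset of terms. The graph has $\nu$ nodes, $t$ edges and maximum degree $d$.

A \emph{placement} $y$ assigns to each edge $e=bb'$ two numbers $y_{b,e},y_{b',e}\in\{1,\dots,L\}$ with sum $L+1$. They are the distances of a token on $e$ from the two ends. A \emph{term at $b$} is a conjunction of conditions $y_{b,e}\le\theta_e$ with $\theta_e\in\{1,\dots,L\}$, one for each $e$ in some nonempty set of edges at $b$. The goal is to maximize the number $\val(y)$ of satisfied terms. The \emph{load} $\Gamma$ is the largest number of terms that mention one edge. Note that for $\theta<L$ the condition $y_{b,e}>\theta$ is itself a term, namely $y_{b',e}\le L-\theta$ at $b'$.

\subsubsection*{Correction terms.}
Eliminating a path has a cost that depends on its token, and we first add terms to cancel it. On the path $1,\dots,L$, let the \emph{size} of an interval $I$ be $|I|+[1\in I]+[L\in I]$. Let $f(i)$ be the minimum of $\sum_{v\ne i}\mathrm{size}(C_v)$ over the orderings of the path that end with $i$. Dynamic programming over intervals computes $f$. We have $f(i)=f(L+1-i)\le L^2$, so we may write $f(y_e)$ without naming an end of $e$.

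For each edge $e=bb'$ and each $i$, add $f(i)$ copies of each of the terms $y_{b,e}\le i$ and $y_{b',e}\le L+1-i$. Both hold if $y_{b,e}=i$, and exactly one holds otherwise. The new value is therefore
\begin{equation}\label{eq:val}
\val'(y)=\val(y)+\sum_e f(y_e)+t\sum_i f(i).
\end{equation}
The new load is at most $\Gamma'=\Gamma+2L^3$. Let $T\le t\Gamma'$ be the new number of terms, and set
\[
W=10d+\Gamma',\qquad K=W\Gamma'.
\]

\subsubsection*{The graph.}
We build $G$ as follows.
\begin{enumerate}
\item Take a clique $Z$, divided into parts $Z_0,Z_1,Z_2,Z_3$ of size $K$.
\item For each node $b$ of color $j$ take a clique of $W$ vertices, the \emph{body} $b$. Join it completely to $Z\setminus Z_j$.
\item For each edge $e=bb'$ take a path of $L$ vertices, the \emph{arm} $e$. Join one end completely to body $b$ and the other to body $b'$.
\item For each node $b$ of color $j$, assign distinct vertices of $Z_j$ to its at most $d\Gamma'\le K$ terms. Different nodes may reuse vertices. For each condition $y_{b,e}\le\theta$ of a term, join the term's vertex to the $\theta$th vertex of arm $e$, counted from $b$.
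\item Add edges from arms to $Z_0$ until each inner vertex of an arm has exactly $W$ neighbors in $Z$ and each end has exactly $W+1$. Use each vertex of $Z_0$ at most once per arm.
\end{enumerate}
The last step is possible because $\Gamma'\le W$ and $LW+2\le K$. The ends of an edge of $R$ have different colors, so no vertex of $Z$ has two neighbors on one arm. Every interval $I$ of an arm therefore satisfies
\begin{equation}\label{eq:int}
|N(I)|=2+W\cdot\mathrm{size}(I).
\end{equation}

\subsection{Analysis}\label{sec:ana2}

\begin{lemma}\label{lem:sat}
Let $\phi$ be a formula on $N$ variables, with at most three literals per clause and each variable in at most three clauses. For large $N$ one can compute in polynomial time a token instance and an integer $c_0$ such that
\[
L\le N^{1/100},\quad t=O(N/\log N),\quad d=O(N^{3/4}),\quad\Gamma=O(L^5),
\]
and $\max_y\val(y)-c_0$ is the largest number of simultaneously satisfiable clauses.
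\end{lemma}
\begin{proof}
Let $L$ be the largest power of two not exceeding $N^{1/100}$. Divide the clauses into $O(N^{1/4})$ groups of size $O(N^{3/4})$. The \emph{type} of a variable is the set of groups in which it occurs, so there are $O(N^{3/4})$ types. Divide the variables of each type into \emph{bundles} of $\log_2L$ variables, padding the last bundle with dummies. There are $O(N/\log N)$ bundles. Identify the assignments to a bundle with $1,\dots,L$.

The graph $R$ has a node of color 3 for each group. For each bundle $\beta$ it has nodes $\beta^+$ and $\beta^-$ of colors 1 and 2, joined to each other and to each group in the type of $\beta$. Each bundle thus owns at most seven edges, and the bounds on $t$ and $d$ follow. Call $\beta$ \emph{consistent with value $a$} if $y_{\beta^+,e}=a$ for all edges at $\beta^+$ and $y_{\beta^-,e}=L+1-a$ for all edges at $\beta^-$.

Consider a clause in group $g$. For each satisfying choice of values for its bundles, add a \emph{clause term} at $g$. For each bundle $\beta$ of the clause, with chosen value $a$, this term has the conditions
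\[
y_{g,g\beta^-}\le a\qquad\text{and}\qquad y_{g,g\beta^+}\le L+1-a.
\]
A consistent bundle meets both conditions exactly when its value is $a$. So when all bundles are consistent, the satisfied clause terms count the satisfied clauses. The edges of one bundle are mentioned by at most $3L^3\log_2L$ clause terms, which is less than $\mu=3L^4$.

Next consider a node $b\in\{\beta^+,\beta^-\}$, two edges $e,e'$ at $b$, and $1\le\theta<L$. For each such choice add $\mu$ copies of the four terms in
\[
2\,[y_{b,e}\le\theta\text{ and }y_{b,e'}\le\theta]+[y_{b,e}>\theta]+[y_{b,e'}>\theta].
\]
This expression is 1 if exactly one of the two distances exceeds $\theta$, and 2 otherwise. Hence these terms reach their maximum for $\beta$ when $\beta$ is consistent, and fall short by at least $\mu$ when it is not. Making an inconsistent bundle consistent therefore increases the value, so all bundles are consistent in an optimal placement. Let $c_0$ be the sum of these maxima. The load is $O(\mu L)=O(L^5)$. \qed
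\end{proof}

Call an ordering of $G$ \emph{normal} if $Z$ comes last and every body is consecutive. In a normal ordering we treat a body $b$ as one item, and write $C_b$ for the set $C_v$ of its last vertex. An arm vertex $v$ \emph{costs} $|N(C_v)|$ and a body $b$ \emph{costs} $W|N(C_b)|$. The total cost is the number of edges of the resulting chordal graph that lie neither inside $Z$ nor inside a body. Let $m_0$ be the number of such edges in $G$.

\begin{lemma}\label{lem:normal}
The least cost of a normal ordering is $\fin(G)+m_0$.
\end{lemma}
\begin{proof}
It suffices to find a minimum chordal supergraph $H$ with a normal perfect elimination ordering. Start from any minimum one. For each body in turn, pick its vertex with the fewest neighbors in $H$ and give the whole body that closed neighborhood. Deleting vertices and adding true twins preserve chordality. The graph still contains $G$, the number of edges does not grow, and earlier bodies remain sets of twins.

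A chordal graph is complete or has two nonadjacent simplicial vertices. So while vertices outside the clique $Z$ remain, one of them is simplicial, and then so are its twins. Repeatedly removing such an arm vertex or body gives the ordering. \qed
\end{proof}

A local improvement argument now forces every arm to have a token.

\begin{lemma}\label{lem:bodies}
In a normal ordering of least cost, no set $C_b$ contains a body other than $b$.
\end{lemma}
\begin{proof}
Suppose $C_b$ contains another body. It is connected and avoids $Z$, so it contains a body adjacent to $b$ in $R$. That body has a different color, so $Z\subseteq N(C_b)$. Hence $X=|N(C_b)|\ge4K$.

Let $A$ be the set of arm vertices that are adjacent to $b$ and precede it, so $|A|\le d$. Move $b$ to the front of the ordering, and move $A$ to the old place of $b$. Let primes denote the new components. We compare the costs item by item.
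\begin{itemize}
\item Items that followed $b$ have the same predecessors as before, and so the same cost.
\item Let $v\notin A$ be an item that preceded $b$. None of its new predecessors is adjacent to $b$, and neither is $v$. Thus $C'_v\subseteq C_v$ and $N(C'_v)\subseteq N(C_v)\cup A$. If $C_v$ avoids $A$ then $C'_v=C_v$. Otherwise the neighborhood loses the $W\ge d$ vertices of $b$. In both cases the cost does not grow.
\item For $a\in A$ we have $N(C'_a)\subseteq N(C_b)\cup A$, so $a$ now costs at most $X+d$.
\item The cost of $b$ falls from $WX$ to at most $W(3K+d)$.
\end{itemize}
Since $X\ge4K$, $W\ge10d$ and $K\ge2d$, the total change is at most
\[
d(X+d)+W(3K+d-X)\le d(4K+d)-W(K-d)<0.
\]
This contradicts the choice of the ordering. \qed
\end{proof}

Let $\Lambda$ be the line graph of $R$, and let $\lambda=|E(\Lambda)|+\fin(\Lambda)\le t^2$. For a placement $y$ define
\[
F(y)=\underbrace{\sum_e\bigl(2(L-1)+Wf(y_e)\bigr)}_{F_1}
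+\underbrace{W\bigl(2t+3K\nu+T-\val'(y)\bigr)}_{F_2}
+\underbrace{4Kt+\lambda}_{F_3}.
\]

\begin{lemma}\label{lem:formula}
The least cost of a normal ordering is $\min_yF(y)$.
\end{lemma}
\begin{proof}
A placement selects one vertex $\tau_e$ of each arm $e$, its token. The \emph{leg} of $e$ at $b$ consists of the $y_{b,e}-1$ vertices between $b$ and $\tau_e$. By construction, the vertex of a term at $b$ has a neighbor in this leg exactly when the term has a condition on $e$ that $y$ violates.

\emph{Upper bound.} Given $y$, start with the non-token vertices of each arm, in an order attaining $f(y_e)$. By (\ref{eq:int}) they cost $F_1$. Continue with the bodies. For a body $b$ of color $j$, the set $C_b$ consists of $b$ and its legs. Its neighborhood consists of $Z\setminus Z_j$, the tokens of the arms at $b$, and the vertices of the violated terms at $b$. So the bodies cost $F_2$.

Then list the tokens according to an ordering of $\Lambda$ that attains $\lambda$. Write $D_e$ for the set $C_e$ of that ordering of $\Lambda$. The set $C_{\tau_e}$ contains two bodies of different colors, so its neighborhood contains $Z$. Its other neighbors are the tokens of the neighbors of $D_e$ in $\Lambda$. So the tokens cost $F_3$.

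\emph{Lower bound.} Take a normal ordering of least cost. Let $\tau_e$ be the last vertex of arm $e$, and let $y$ be the corresponding placement. By Lemma \ref{lem:bodies}, $\tau_e$ comes after both bodies of $e$.

Order $\Lambda$ as the tokens are ordered, and define $D_e$ as before. Then $C_{\tau_e}$ contains all arms of $D_e$ and their bodies, so its neighborhood contains $Z$. If $e'$ is a neighbor of $D_e$ in $\Lambda$, then arm $e'$ is attached to a body in $C_{\tau_e}$, while $\tau_{e'}\notin C_{\tau_e}$. So $N(C_{\tau_e})$ contains a vertex of arm $e'$. Hence the tokens cost at least $F_3$.

Call an arm \emph{irregular} if it has a non-token vertex $v$ such that $C_v$ contains a body. Let $q$ be the number of irregular arms. Such a vertex $v$ costs at least $3K$. In a regular arm, the sets $C_v$ of the non-token vertices are intervals of the arm. By (\ref{eq:int}) these vertices cost at least $2(L-1)+Wf(y_e)$ together. This quantity is at most $K$ for every arm, so the non-token arm vertices cost at least $F_1+2Kq$.

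Finally let $b$ be a body of color $j$. The set $N(C_b)$ contains $Z\setminus Z_j$. It also contains a vertex of each arm at $b$, because the token of that arm follows $b$. If the arm is regular then its whole leg at $b$ precedes $b$, since otherwise the last vertex $v$ of the leg would have $b\subseteq C_v$. So $N(C_b)$ contains the vertex of every violated term at $b$ that mentions only regular arms. At most $q\Gamma'$ terms mention an irregular arm. The bodies therefore cost at least $F_2-Wq\Gamma'=F_2-Kq$.

The three bounds sum to at least $F(y)$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{thm:fill}]
By the sparsification lemma \cite{IPZ} and the usual replacement of each variable by a cycle of copies, the ETH excludes a $2^{o(N)}$-time satisfiability algorithm for the formulas of Lemma \ref{lem:sat}. Given such a formula, build the token instance and the graphs $G$ and $\Lambda$. This takes polynomial time.

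By (\ref{eq:val}), the values $f(y_e)$ cancel in $F(y)$. Lemmas \ref{lem:normal} and \ref{lem:formula} then give
\[
\fin(G)=c_1+\fin(\Lambda)-W\max_y\val(y),
\]
where $c_1$ is computable in polynomial time. By Lemma \ref{lem:sat}, the two numbers $\fin(G)$ and $\fin(\Lambda)$ thus determine whether the formula is satisfiable.

It remains to bound them. The $3KW\nu$ edges between the bodies and $Z$ are counted in $m_0$. Also $F_1\le Kt$, $2Wt\le Kt$ and $WT\le Kt$. Therefore $\fin(G)\le t^2+7Kt$, and $\fin(\Lambda)\le t^2$. We have $\Gamma'=O(N^{1/20})$ and $W=O(N^{3/4})$, so $K=O(N^{4/5})$. Both numbers are thus at most some $k=O(N^2/\log^2N)$, for which $\sqrt k\log k=O(N)$.

An algorithm with runtime $O^*(2^{o(\sqrt k\log k)})$, run on both graphs for each parameter up to this $k$, would decide the formula in time $2^{o(N)}$. \qed
\end{proof}

\end{document}
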